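\documentclass{amsart}
\usepackage{hyperref}
\usepackage{mathtools}
\usepackage{amssymb}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\makeatletter
\def\subsection{\@startsection{subsection}{3}%
  \z@{.5\linespacing\@plus.7\linespacing}{.1\linespacing}%
  {\normalfont\itshape}}
\makeatother

\title{Approximating matrices of rank $r$ by mixture models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every probability matrix of rank $r$ is within $\ell_1$-distance $\eps$ of a probability matrix of nonnegative rank at most $\exp(O(\sqrt r/\eps^2))$, whatever its size and its marginals. We prove this bound and show that the exponent $\sqrt r$ is optimal for every sufficiently small fixed $\eps$.
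\end{abstract}

\maketitle

\section{Introduction}

A nonnegative matrix has \textit{nonnegative rank} at most $k$ if it is a sum of $k$ nonnegative matrices of rank at most one. We call a nonnegative matrix whose entries sum to one a \textit{probability matrix}. The probability matrices of nonnegative rank at most $k$ form the \textit{$k$-th mixture model}. It is a semialgebraic subset of the variety of matrices of rank at most $k$. For $k=3$, its boundary in this variety was described by Kubjas, Robeva and Sturmfels~\cite{KRS}, and the ideals of the boundary components by Eggermont, Horobe\c{t} and Kubjas~\cite{EHK}.

Outside this boundary, the rank gives no control over the nonnegative rank. Matrices of rank three have unbounded nonnegative rank~\cite{FRT}, and small submatrices do not certify it (\cite{MOI}, \cite[Section 5]{EHK}). We study how much of this gap remains when a small error is allowed. Let $\kappa(r,\eps)$ be the least $k$ such that every probability matrix of rank at most $r$, of any size, is within entrywise $\ell_1$-distance $\eps$ of the $k$-th mixture model. A covering argument gives $\kappa(r,\eps)\le(3/\eps)^r$. We determine the order of $\log\kappa(r,\eps)$ as a function of $r$:

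\begin{theorem}\label{main_theorem}
There are absolute constants $C,c,\eps_0>0$ with the following properties.
\begin{itemize}
\item[(a)] For all $r\ge1$ and $0<\eps\le1$ we have $\log\kappa(r,\eps)\le C\sqrt r/\eps^2$.
\item[(b)] For all sufficiently large $r$ we have $\log\kappa(r,\eps_0)\ge c\sqrt r$.
\end{itemize}
In particular, $\kappa(r,\eps)=\exp(\Theta(\sqrt r))$ for every fixed $\eps\le\eps_0$.
\end{theorem}

The question is a statistical one. A distribution in the $k$-th mixture model is explained by a hidden variable with $k$ states. Low rank is the algebraic relaxation of this property, and it is the assumption used by spectral estimators, see for instance~\cite{JO}. Theorem~\ref{main_theorem} says how many hidden states are needed to explain a distribution that is only known to have low rank. The $k$-th mixture model approximates all distributions of rank $o(\log^2k)$, and it misses some of rank $O(\log^2k)$. Up to logarithmic factors, part (a) also holds for the Kullback--Leibler divergence, which maximum likelihood estimation minimizes (Corollary~\ref{cor:KL}).

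We know of no earlier bound of the form $\exp(o(r))$ for arbitrary nonnegative matrices. For matrices with entries in $\{0,1\}$, Lovett~\cite{LOV} bounded the exact nonnegative rank by $\exp(O(\sqrt r\log r))$, and Sudakov and Tomon~\cite{ST} removed the logarithm. The log-rank conjecture predicts a much smaller bound for such matrices, whereas for general distributions the square root is the truth. The result closest to (a) is due to Barak, Kothari and Steurer~\cite{BKS}. They showed that every real square matrix of rank $r$ has one submatrix of relative size $\exp(-\sqrt r\operatorname{poly}(1/\eps))$ that is close to rank one. We need to account for almost all of the mass of the matrix, and for this we use nonnegativity. Barvinok~\cite[Theorem 5.1]{BAR} approximated matrices with entries in $[0,1]$ by matrices whose positive semidefinite rank is polynomial in $r$. Approximation of Kronecker powers in the $\ell_1$-norm was studied in~\cite{BJLP}.

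Our proof of (a) trades entropy against the trace norm. It is inspired by the correlated rounding in~\cite{ROT,BKS} and by the entropy-efficient decompositions of Eldan~\cite{ELD}. Its last step is the sampling argument of Wyner~\cite{WYN}. The proof of (b) adapts an idea of Chakrabarti and Regev~\cite{CR}.

The paper is organized as follows. Section~\ref{section:definitions} fixes the notation. In Section~\ref{section:upper} we decompose a matrix of rank $r$ into pieces that are close to nonnegative rank two, and deduce part (a). In Section~\ref{section:lower} we construct the matrices that prove part (b). Section~\ref{section:problems} lists some open problems.

\section{Definitions}\label{section:definitions}

We write $\|M\|_1=\sum_{i,j}|M_{ij}|$ and $z^\pm=\max(\pm z,0)$. Logarithms are natural, and $D(\cdot\|\cdot)$ is the Kullback--Leibler divergence.

Until the end of Section~\ref{section:upper} we fix an $m\times n$ probability matrix $P$ of rank at most $r$. We may assume that it has no zero row or column. Let $\mu$ and $\nu$ be its vectors of row sums and column sums, and put
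\[
F_{ij}=\frac{P_{ij}}{\mu_i\nu_j}.
\]
The matrix $F$ is nonnegative and has rank at most $r$.

A \textit{pair} $(\alpha,\beta)$ consists of probability vectors $\alpha\in\R^m$ and $\beta\in\R^n$. We write
\[
F(i,\beta)=\sum_j\beta_jF_{ij},\qquad F(\alpha,j)=\sum_i\alpha_iF_{ij},\qquad E(\alpha,\beta)=\sum_{i,j}\alpha_i\beta_jF_{ij}.
\]
The \textit{centered matrix} of the pair is
\[
\widetilde F_{ij}=F_{ij}-F(i,\beta)-F(\alpha,j)+E(\alpha,\beta).
\]
Let $\sigma_1(\alpha,\beta)\ge\sigma_2(\alpha,\beta)\ge\cdots$ be the singular values of $(\sqrt{\alpha_i}\,\widetilde F_{ij}\sqrt{\beta_j})$. This matrix arises from $(\sqrt{\alpha_i}\,F_{ij}\sqrt{\beta_j})$ by multiplying with an orthogonal projection on each side, so at most $r$ of them are nonzero. We define
\[
N(\alpha,\beta)=\sum_\ell\sigma_\ell(\alpha,\beta),\qquad
V(\alpha,\beta)=\sum_\ell\sigma_\ell(\alpha,\beta)^2=\sum_{i,j}\alpha_i\beta_j\widetilde F_{ij}^2 .
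\]
The functions $E,N,V$ are continuous, and $E=0$ implies $N=V=0$. By the Cauchy--Schwarz inequality, the matrix $(P_{ij}/\sqrt{\mu_i\nu_j})$ has operator norm at most one. Hence
\begin{equation}\label{eq:start}
E(\mu,\nu)=1,\qquad N(\mu,\nu)\le r,\qquad \sum_{i,j}P_{ij}F_{ij}\le r.
\end{equation}

A \textit{splitting} of $\alpha$ is an expression $\alpha=\sum_wq_w\alpha^w$ as a finite convex combination of probability vectors, with all $q_w>0$. A family $(q_w,\alpha^w,\beta^w)$ is a \textit{paired splitting} of $(\alpha,\beta)$ if
\[
\alpha=\sum_wq_w\alpha^w\quad\text{and}\quad\beta=\sum_wq_w\beta^w .
\]
It is a \textit{product splitting} if it satisfies the stronger condition $\alpha\otimes\beta=\sum_wq_w\,\alpha^w\otimes\beta^w$.

We will minimize averages $\sum_wq_wf(\alpha^w,\beta^w)$ of a continuous function $f$ over all splittings of one of these two kinds. The minima are attained, because the convex hull of a compact set in a finite-dimensional space is compact.

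\section{Approximating a Matrix of Given Rank}\label{section:upper}

We look for a product splitting of $(\mu,\nu)$ whose pairs have small $V$ and are not too far from $(\mu,\nu)$ in divergence. The trace norm $N$ measures our progress. The main point is that, as long as $V$ is large, splitting $\alpha$ alone or $\beta$ alone lowers $N$ cheaply. We find such a splitting by first splitting both sides together.

\subsection{Paired splittings}

The first lemma rests on the nonnegativity of $F$. A paired splitting can turn a large singular value into a decrease of $E$, and $E$ cannot drop below zero.

\begin{lemma}\label{lem:positivity}
Let $(\alpha,\beta)$ be a pair. For every $\theta>0$ there is a paired splitting $(q_w,\alpha^w,\beta^w)$ with $\sigma_1(\alpha^w,\beta^w)\le\theta$ for all $w$, such that the numbers
\[
K(\theta)=\sum_wq_w\bigl(D(\alpha^w\|\alpha)+D(\beta^w\|\beta)\bigr)
\]
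are nonincreasing in $\theta$ and satisfy
\[
\theta K(\theta)\le E(\alpha,\beta)\qquad\text{and}\qquad\int_0^\infty K(\theta)\,d\theta\le E(\alpha,\beta).
\]
\end{lemma}

\begin{proof}
Choose a paired splitting that minimizes
\begin{equation}\label{eq:inner}
\sum_wq_w\Bigl(E(\alpha^w,\beta^w)+\theta D(\alpha^w\|\alpha)+\theta D(\beta^w\|\beta)\Bigr),
\end{equation}
and let $\Phi(\theta)$ be the minimum. Since $F\ge0$, comparison with the trivial splitting gives
\[
0\le\theta K(\theta)\le\Phi(\theta)\le E(\alpha,\beta).
\]
Using the minimizer for $\theta$ as a competitor for $\theta'$ gives $\Phi(\theta')\le\Phi(\theta)+(\theta'-\theta)K(\theta)$. So $\Phi$ is concave, $K$ is nonincreasing, and $\Phi'=K$ almost everywhere. The bound on the integral follows.

Fix $w$ and suppose that $\sigma=\sigma_1(\alpha^w,\beta^w)$ is positive. The top singular vectors yield functions $f$ and $g$, of mean zero and variance one under $\alpha^w$ and $\beta^w$ respectively, with $\sum_{i,j}\alpha^w_i\beta^w_jf_ig_jF_{ij}=-\sigma$. For small $\delta>0$, replace $(\alpha^w,\beta^w)$ by the two pairs
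\[
\bigl(\alpha^w(1+\delta f),\ \beta^w(1+\delta g)\bigr)\quad\text{and}\quad\bigl(\alpha^w(1-\delta f),\ \beta^w(1-\delta g)\bigr),
\]
each with weight $q_w/2$. This is again a paired splitting. On average over the two new pairs, $E$ decreases by $\delta^2\sigma$, and each of the two divergences increases by $\delta^2/2+O(\delta^3)$. Thus \eqref{eq:inner} changes by $q_w\delta^2(\theta-\sigma)+O(\delta^3)$, and minimality forces $\sigma\le\theta$.
\end{proof}

The second lemma shows that such a paired splitting already lowers $N$ when only one of its two sides is used.

\begin{lemma}\label{lem:trace}
Let $(q_w,\alpha^w,\beta^w)$ be a paired splitting of $(\alpha,\beta)$, and let $\theta>0$. Suppose that the pairs with $\sigma_1(\alpha^w,\beta^w)\le\theta$ have total weight at least $q$. Then
\[
\sum_wq_w\bigl(N(\alpha^w,\beta)+N(\alpha,\beta^w)\bigr)\le2N(\alpha,\beta)-q\,S(\theta),
\]
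where $S(\theta)=\sum_\ell\bigl(\sigma_\ell(\alpha,\beta)/2-\theta\bigr)^+$.
\end{lemma}

\begin{proof}
We discard the rows and columns outside the supports of $\alpha$ and $\beta$. Let $\sigma_1,\dots,\sigma_s$ be the nonzero singular values of $(\alpha,\beta)$ and put $\Sigma=\operatorname{diag}(\sigma_1,\dots,\sigma_s)$. The singular value decomposition gives vectors $a_i,b_j\in\R^s$ with $\widetilde F_{ij}=\langle a_i,b_j\rangle$, such that the covariance matrices of $a$ under $\alpha$ and of $b$ under $\beta$ both equal $\Sigma$.

For another pair $(\alpha',\beta')$, let $\bar a,\bar b$ be the means and $A(\alpha'),B(\beta')$ the covariance matrices of $a$ and $b$. The difference $F_{ij}-\langle a_i,b_j\rangle$ is a function of $i$ plus a function of $j$. So the centered matrix of $(\alpha',\beta')$ is $\langle a_i-\bar a,b_j-\bar b\rangle$, and the nonzero $\sigma_\ell(\alpha',\beta')$ are the nonzero singular values of $A(\alpha')^{1/2}B(\beta')^{1/2}$.

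Fix $w$. By polar decomposition there are orthogonal matrices $O,O'$ such that, for $U=OA(\alpha^w)^{1/2}$ and $U'=O'B(\beta^w)^{1/2}$, both $U\Sigma^{1/2}$ and $U'\Sigma^{1/2}$ are positive semidefinite. Let $u_\ell$ and $u'_\ell$ be the rows of $U$ and $U'$. Then
\[
N(\alpha^w,\beta)+N(\alpha,\beta^w)=\tr\bigl((U+U')\Sigma^{1/2}\bigr)\le\sum_\ell\sqrt{\sigma_\ell}\,|u_\ell+u'_\ell|.
\]
The inequality of arithmetic and geometric means bounds each term in two ways:
\begin{align*}
\sqrt{\sigma_\ell}\,|u_\ell+u'_\ell|&\le\sigma_\ell+\tfrac12\bigl(|u_\ell|^2+|u'_\ell|^2\bigr),\\
\sqrt{\sigma_\ell}\,|u_\ell+u'_\ell|&\le\tfrac12\sigma_\ell+\langle u_\ell,u'_\ell\rangle+\tfrac12\bigl(|u_\ell|^2+|u'_\ell|^2\bigr).
\end{align*}
The number $\langle u_\ell,u'_\ell\rangle$ is an entry of $UU'^{\,T}$, which has operator norm $\sigma_1(\alpha^w,\beta^w)$. If this norm is at most $\theta$, we use the better of the two bounds for each $\ell$ and obtain
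\[
N(\alpha^w,\beta)+N(\alpha,\beta^w)\le\tr\Sigma-S(\theta)+\tfrac12\bigl(\tr A(\alpha^w)+\tr B(\beta^w)\bigr).
\]
For the other $w$ the same holds without the term $S(\theta)$. By the law of total variance, the averages of $\tr A(\alpha^w)$ and of $\tr B(\beta^w)$ over $w$ are at most $\tr\Sigma=N(\alpha,\beta)$. Averaging over $w$ finishes the proof.
\end{proof}

\subsection{Stable pairs}

Let $(\alpha,\beta)$ be a pair. We define the \textit{cost} of a splitting $\alpha=\sum_wq_w\alpha^w$ to be
\begin{equation}\label{eq:cost}
\sum_{i:\,\alpha_i>0}\alpha_iF(i,\beta)\,d_i,\qquad\text{where}\quad d_i=\sum_wq_w\frac{\alpha^w_i}{\alpha_i}\log\frac{\alpha^w_i}{\alpha_i}.
\end{equation}
Jensen's inequality gives $d_i\ge0$, and we have $\sum_i\alpha_id_i=\sum_wq_wD(\alpha^w\|\alpha)$. The cost of a splitting of $\beta$ is defined symmetrically.

We call $(\alpha,\beta)$ \textit{$\lambda$-stable} if, for every splitting of $\alpha$, the decrease
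\[
N(\alpha,\beta)-\sum_wq_wN(\alpha^w,\beta)
\]
is at most $\lambda$ times the cost, and the same holds for every splitting of $\beta$. A $\lambda$-stable pair is also $\lambda'$-stable for all $\lambda'\ge\lambda$.

\begin{prop}\label{prop:stable}
Let $(\alpha,\beta)$ be $\lambda$-stable with $E=E(\alpha,\beta)>0$. Put $t=N(\alpha,\beta)/E$.
\begin{itemize}
\item[(a)] If $\lambda\le1/18$, then $V(\alpha,\beta)\le256\lambda E^2$.
\item[(b)] If $t>0$, then $1/\lambda\le48/t+128r/t^2$.
\end{itemize}
\end{prop}

\begin{proof}
We first set aside the rows and columns with a large mean. By Markov's inequality, the set $I=\{i:F(i,\beta)\le2E\}$ has $\alpha$-measure at least $1/2$. Let $\alpha^\circ$ be $\alpha$ conditioned on $I$. Then $\alpha^\circ\le2\alpha$, so $\alpha^*=2\alpha-\alpha^\circ$ is a probability vector. Define $\beta^\circ$ and $\beta^*$ in the same way. We have $E(\alpha^\circ,\beta^\circ)\le4E$.

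Apply Lemma~\ref{lem:positivity} to $(\alpha^\circ,\beta^\circ)$. For each $\theta>0$ it gives a paired splitting $(q_w,\alpha^w,\beta^w)$, and
\begin{equation}\label{eq:K}
\theta K(\theta)\le4E,\qquad\int_0^\infty K(\theta)\,d\theta\le4E.
\end{equation}
Halve all the weights and add the pair $(\alpha^*,\beta^*)$ with weight $1/2$. This is a paired splitting of $(\alpha,\beta)$, to which Lemma~\ref{lem:trace} applies with $q=1/2$.

We estimate the cost of the resulting splitting of $\alpha$. Put $K_1=\sum_wq_wD(\alpha^w\|\alpha^\circ)$. Since $\alpha^\circ\le2\alpha$ and $\alpha^*\le2\alpha$, we have $\sum_i\alpha_id_i\le\log2+K_1/2$. For $i\notin I$ we have $d_i=\log2$, and for $i\in I$ we have $F(i,\beta)\le2E$. So the cost is at most
\[
E\log2+2E(\log2+K_1/2)\le E(3+K_1).
\]
The corresponding estimate holds for $\beta$, so the two costs add up to at most $E(6+K(\theta))$. Stability and Lemma~\ref{lem:trace} now give
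\begin{equation}\label{eq:key}
S(\theta)\le2\lambda E\bigl(6+K(\theta)\bigr)\qquad\text{for all }\theta>0.
\end{equation}

Write $V,N,\sigma_1$ for the values at $(\alpha,\beta)$. The integral of $S$ over $(0,\sigma_1/2)$ equals $V/8$. Integrating \eqref{eq:key}, and using \eqref{eq:K} and $\sigma_1\le\sqrt V$, we find
\[
V/8\le6\lambda E\sqrt V+8\lambda E^2\le V/16+144\lambda^2E^2+8\lambda E^2 .
\]
For $\lambda\le1/18$ this gives (a).

For (b), take $\theta=N/(4r)$. At most $r$ singular values are nonzero, so $S(\theta)\ge N/2-r\theta=N/4$. By \eqref{eq:K} we have $K(\theta)\le16r/t$. So \eqref{eq:key} yields $t\le48\lambda+128\lambda r/t$.
\end{proof}

We can now construct the product splitting. We measure the distance of a pair from $(\mu,\nu)$ by the continuous function
\[
J(\alpha,\beta)=\sum_{i,j}\alpha_i\beta_jF_{ij}\log\frac{\alpha_i\beta_j}{\mu_i\nu_j}.
\]
For a splitting $\alpha=\sum_wq_w\alpha^w$, the terms with $\log(\beta_j/\nu_j)$ are linear in $\alpha$. It follows that $\sum_wq_wJ(\alpha^w,\beta)-J(\alpha,\beta)$ is exactly the cost \eqref{eq:cost}. The same is true for splittings of $\beta$.

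\begin{prop}\label{prop:splitting}
For every $0<\eta\le1$ there is a product splitting $(q_w,\alpha^w,\beta^w)$ of $(\mu,\nu)$ with
\[
\sum_wq_wJ(\alpha^w,\beta^w)\le\frac{800\sqrt r}{\eta}
\]
and $V(\alpha^w,\beta^w)\le\eta^2E(\alpha^w,\beta^w)^2$ for all $w$.
\end{prop}

\begin{proof}
Put $\Lambda=1024/\eta^2$ and $t_0=\sqrt{512r/\Lambda}$. Consider the concave increasing function
\[
\phi(t)=\frac{\Lambda t_0t}{t_0+t}+\frac{50t}{t_0}\qquad(t\ge0).
\]
It has the three properties that we need:
\begin{align}
\phi(r)&\le\Lambda t_0+50r/t_0\le25\sqrt{r\Lambda}=800\sqrt r/\eta,\label{eq:phi1}\\
\phi'(t)&>128r/t^2+48/t\quad\text{for }t\ge t_0,\label{eq:phi2}\\
\phi'(t)&\ge\Lambda/4\quad\text{for }t\le t_0.\label{eq:phi3}
\end{align}
Define $\Psi=E\,\phi(N/E)$ on pairs with $E>0$, and $\Psi=0$ on pairs with $E=0$. This function is continuous and nonnegative. Choose a product splitting of $(\mu,\nu)$ that minimizes the average of $\Psi+J$. By \eqref{eq:start}, the trivial splitting has value at most $\phi(r)$. So \eqref{eq:phi1} gives the bound on the average of $J$.

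Let $(\alpha,\beta)$ be a pair of the minimizing splitting. If $E(\alpha,\beta)=0$, then $V(\alpha,\beta)=0$. Otherwise put $t=N(\alpha,\beta)/E(\alpha,\beta)$. We claim that $(\alpha,\beta)$ is $\lambda$-stable for $\lambda=1/\phi'(t)$.

Let $\alpha=\sum_zp_z\alpha^z$ be a splitting. The graph of $\phi$ lies below its tangent at $t$, so
\[
\Psi(\alpha^z,\beta)\le\phi(t)E(\alpha^z,\beta)+\phi'(t)\bigl(N(\alpha^z,\beta)-tE(\alpha^z,\beta)\bigr).
\]
Since $E$ is linear in $\alpha$, averaging gives
\[
\sum_zp_z\Psi(\alpha^z,\beta)\le\Psi(\alpha,\beta)-\phi'(t)\Bigl(N(\alpha,\beta)-\sum_zp_zN(\alpha^z,\beta)\Bigr).
\]
Replacing $(\alpha,\beta)$ by the pairs $(\alpha^z,\beta)$ produces another product splitting of $(\mu,\nu)$. By minimality, the decrease of $\Psi$ is at most the increase of $J$, which is the cost. The same argument applies to splittings of $\beta$, and the claim follows.

Now Proposition~\ref{prop:stable}(b) and \eqref{eq:phi2} show that $t<t_0$. By \eqref{eq:phi3} the pair is $(4/\Lambda)$-stable, and Proposition~\ref{prop:stable}(a) gives $V\le1024E^2/\Lambda=\eta^2E^2$.
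\end{proof}

\subsection{From splittings to mixtures}

On a pair with small $V$, the matrix $F$ is close to a function of the row plus a function of the column. We need both functions to be nonnegative.

\begin{lemma}\label{lem:ranktwo}
For every pair $(\alpha,\beta)$ there are nonnegative vectors $u\in\R^m$ and $v\in\R^n$ with
\[
\sum_{i,j}\alpha_i\beta_j\,|F_{ij}-u_i-v_j|\le3\sqrt{V(\alpha,\beta)}.
\]
\end{lemma}

\begin{proof}
Write $F_{ij}-\widetilde F_{ij}=g_i+h_j$. We may add a constant to $g$ and subtract it from $h$. Choose this constant so that $\mathbb E_\alpha\,g^-+\mathbb E_\beta\,h^-$ is minimal. This expression is a convex function of the constant and tends to infinity in both directions. Its one-sided derivatives at the minimum show that
\[
\beta(h<0)\le\alpha(g\le0)\qquad\text{and}\qquad\alpha(g<0)\le\beta(h\le0).
\]
If $g_i\le0$ and $h_j\le0$, then $F_{ij}\ge0$ implies $\widetilde F_{ij}\ge g_i^-+h_j^-$. Therefore
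\begin{align*}
V(\alpha,\beta)&\ge\beta(h\le0)\,\mathbb E_\alpha\bigl[(g^-)^2\bigr]+\alpha(g\le0)\,\mathbb E_\beta\bigl[(h^-)^2\bigr]\\
&\ge\alpha(g<0)\,\mathbb E_\alpha\bigl[(g^-)^2\bigr]+\beta(h<0)\,\mathbb E_\beta\bigl[(h^-)^2\bigr]\\
&\ge(\mathbb E_\alpha\,g^-)^2+(\mathbb E_\beta\,h^-)^2,
\end{align*}
by the Cauchy--Schwarz inequality. Take $u=g^+$ and $v=h^+$. Then $F_{ij}-u_i-v_j=\widetilde F_{ij}-g_i^--h_j^-$, whose mean absolute value is at most $(1+\sqrt2)\sqrt{V(\alpha,\beta)}$.
\end{proof}

It remains to reduce the number of pieces by sampling.

\begin{theorem}\label{theorem:upper}
For every $0<\eps\le1$ there is a probability matrix $Q$ with $\|P-Q\|_1\le\eps$ whose nonnegative rank is at most $\exp(C\sqrt r/\eps^2)$, where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Let $\eta=\eps/12$ and take the product splitting of Proposition~\ref{prop:splitting}. Put
\[
L^w_{ij}=\frac{\alpha^w_i\beta^w_j}{\mu_i\nu_j},\qquad P^w_{ij}=P_{ij}L^w_{ij}=\alpha^w_i\beta^w_jF_{ij}.
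\]
By Lemma~\ref{lem:ranktwo} there are matrices $Q^w$, of the form $\alpha^w_i\beta^w_j(u_i+v_j)$ and hence of nonnegative rank at most two, with $\|P^w-Q^w\|_1\le3\eta E(\alpha^w,\beta^w)$.

Let $w$ be random with law $q$. Then $\mathbb E\,L^w_{ij}=1$ for all $i,j$, and $\mathbb E\|P^w-Q^w\|_1\le3\eta$. Put $H=800\sqrt r/\eta$ and $T=(H+1)/\eta$. We have
\[
\sum_{i,j}P_{ij}\,\mathbb E\bigl[L^w_{ij}\log L^w_{ij}\bigr]=\sum_wq_wJ(\alpha^w,\beta^w)\le H.
\]
Since $z\log z\ge-1$ for all $z\ge0$, this implies
\[
\sum_{i,j}P_{ij}\,\mathbb E\bigl[L^w_{ij}\mathbf 1\{L^w_{ij}>e^T\}\bigr]\le\frac{H+1}{T}=\eta .
\]
The remaining part $L^w_{ij}\mathbf 1\{L^w_{ij}\le e^T\}$ has variance at most $e^T$.

Draw $w_1,\dots,w_k$ independently from $q$, where $k=\lceil e^T/\eta^2\rceil$. Let $\widehat P$ and $\widehat Q$ be the averages of the $P^{w_s}$ and of the $Q^{w_s}$. Treating the two parts of $L^w_{ij}$ separately, we get
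\[
\mathbb E\|\widehat P-P\|_1\le2\eta+\sqrt{e^T/k}\le3\eta .
\]
So some outcome satisfies $\|\widehat Q-P\|_1\le6\eta$. In particular $\bigl|\|\widehat Q\|_1-1\bigr|\le6\eta$, and the probability matrix $Q=\widehat Q/\|\widehat Q\|_1$ is within $12\eta=\eps$ of $P$. Its nonnegative rank is at most $2k$, and $\log(2k)\le804\sqrt r/\eta^2$.
\end{proof}

This proves Theorem~\ref{main_theorem}(a). We also record the version for the likelihood.

\begin{corollary}\label{cor:KL}
For every $0<\delta\le1$ there is a probability matrix $Q'$ with $D(P\|Q')\le\delta$ whose nonnegative rank is at most $\exp\bigl(O(\sqrt r\,\delta^{-2}\log^2(2r/\delta))\bigr)$.
\end{corollary}

\begin{proof}
Take $Q$ from Theorem~\ref{theorem:upper} with $\eps\le1/2$, and put $Q'=(1-\eps)Q+\eps\,\mu\otimes\nu$. The matrix $R=(P-Q')^+$ satisfies $R\le P$ and has total mass $\tau\le2\eps$. We may assume $\tau>0$. If $P_{ij}>Q'_{ij}$, then
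\[
P_{ij}\log\frac{P_{ij}}{Q'_{ij}}\le R_{ij}\Bigl(1+\log\frac{P_{ij}}{Q'_{ij}}\Bigr)\le R_{ij}\log\frac{eF_{ij}}{\eps}.
\]
The other terms of $D(P\|Q')$ are not positive. By Jensen's inequality and \eqref{eq:start},
\[
D(P\|Q')\le\tau\log\frac{er}{\eps\tau}\le2\eps\log\frac{2r}{\eps^2}.
\]
Now let $\eps$ be a small constant multiple of $\delta/\log(2r/\delta)$.
\end{proof}

\section{Lower Bound}\label{section:lower}

In this section we prove Theorem~\ref{main_theorem}(b). Let $\gamma$ be the standard Gaussian measure on $\R^d$, and let $\gamma_1$ be the one on $\R$. For $x,y\in\R^d$ put $Z(x,y)=\langle x,y\rangle/\sqrt d$. Our matrices are discretizations of the probability measure
\[
\Pi=Z^2\cdot(\gamma\otimes\gamma).
\]
Under $\Pi$, the variable $Z$ is often of order one but rarely close to zero. We show that a mixture of few product measures cannot behave in this way.

We use the entropy form of the geometric Brascamp--Lieb inequality, see~\cite{CCE}. It states that if unit vectors $v_s$ of a Euclidean space and numbers $c_s\ge0$ satisfy $\sum_sc_sv_sv_s^T=I$, then every random vector $Y$ in this space satisfies
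\begin{equation}\label{eq:BL}
\sum_sc_s\,D\bigl(\operatorname{law}\langle v_s,Y\rangle\,\|\,\gamma_1\bigr)\le D(\operatorname{law}Y\,\|\,\text{standard Gaussian}).
\end{equation}
By adding terms, we see that $\sum_sc_sv_sv_s^T\preceq I$ suffices.

The following lemma is a variant of the projection theorem of Chakrabarti and Regev~\cite{CR}. Total variation distance means half the $L^1$-distance.

\begin{lemma}\label{lem:projection}
Let $0<\eta\le1/8$, and let $\alpha,\beta$ be probability measures on $\R^d$ whose densities with respect to $\gamma$ are at most $e^{\eta d}$. Then the law of $Z$ under $\alpha\otimes\beta$ is within total variation distance $8\sqrt\eta+2e^{-d/8}$ of a mixture of normal laws $\mathcal N(a,s^2)$ with $1/4\le s\le2$.
\end{lemma}

\begin{proof}
The matrix $M=\mathbb E_\alpha\bigl[\mathbf 1\{|x|\le2\sqrt d\}\,xx^T\bigr]$ has trace at most $4d$. So its eigenvectors with eigenvalue at most $8$ span a subspace $W$ of dimension at least $d/2$. Write $x'$ for the orthogonal projection of $x$ to $W$, and put
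\[
G=\{x:\ |x|\le2\sqrt d,\ |x'|\ge\sqrt d/4\}.
\]
Gaussian concentration gives $\gamma(|x|>2\sqrt d)\le e^{-d/2}$. Markov's inequality for $e^{-7|x'|^2/2}$ gives $\gamma(|x'|<\sqrt d/4)\le e^{7d/32}\,8^{-d/4}\le e^{-d/4}$. Hence $\alpha(G)\ge1-2e^{-d/8}$. For $x\in G$ put $v_x=x'/|x'|$. As operators on $W$,
\begin{equation}\label{eq:frame}
\mathbb E_\alpha\bigl[\mathbf 1_G\,v_xv_x^T\bigr]\preceq\frac{128}{d}\,I .
\end{equation}

Let $y$ have law $\beta$ and write $y=y'+z$ with $y'\in W$ and $z\in W^\perp$. Let $D_z$ be the divergence of the conditional law of $y'$ given $z$ from the standard Gaussian measure on $W$. The chain rule gives $\mathbb E\,D_z\le D(\beta\|\gamma)\le\eta d$. Let $\tau(x,z)$ be the total variation distance between $\gamma_1$ and the conditional law of $\langle v_x,y'\rangle$ given $z$. By Pinsker's inequality, \eqref{eq:BL} and \eqref{eq:frame},
\[
\mathbb E_\alpha\bigl[\mathbf 1_G\cdot2\tau(x,z)^2\bigr]\le\frac{128}{d}\,D_z .
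\]
Here the expectation over $x$ can be replaced by a finite sum, because the mean of the bounded vector $\mathbf 1_G\cdot(v_xv_x^T,\tau(x,z)^2)$ is a finite convex combination of its values. Averaging over $z$ gives $\mathbb E[\mathbf 1_G\,\tau]\le8\sqrt\eta$.

Finally, for $x\in G$ we have
\[
Z=\frac{\langle x,z\rangle}{\sqrt d}+\frac{|x'|}{\sqrt d}\,\langle v_x,y'\rangle .
\]
Given $x$ and $z$, this is within $\tau(x,z)$ of a normal law with standard deviation in $[1/4,2]$.
\end{proof}

\begin{prop}\label{prop:gaussian}
There are absolute constants $\eps_0,\eta>0$ such that the following holds for all large $d$. If $Q$ is a mixture of $k$ absolutely continuous product measures on $\R^d\times\R^d$ and $\|Q-\Pi\|_1\le2\eps_0$, then $k>\eps_0^3e^{\eta d}/3$.
\end{prop}

\begin{proof}
We first construct a test function. Choose $R$ such that $\mathcal N(a,s^2)$ gives mass at most $0.01$ to $[-1,1]$ whenever $|a|>R$ and $1/4\le s\le2$. Let $b\in(0,1/2]$ be a lower bound on $[-1,1]$ for the densities of the laws with $|a|\le R$ and $1/4\le s\le2$. Put
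\[
\delta=\frac b{50},\qquad L=\frac1{2b\delta}\ge1,\qquad\psi=\mathbf 1_{[-1,1]}-L\,\mathbf 1_{[-\delta,\delta]} .
\]
The values of $\psi$ lie in $[1-L,1]$. Its expectation under each $\mathcal N(a,s^2)$ with $1/4\le s\le2$ is at most $0.01$. On the other hand, $Z$ is asymptotically standard normal under $\gamma\otimes\gamma$, and $\int_{-1}^1t^2\,d\gamma_1(t)>0.19$. So for large $d$,
\begin{equation}\label{eq:test}
\int\psi(Z)\,d\Pi\ge0.19-L\delta^2=0.18 .
\end{equation}

Take $\eps_0=1/(100L)$, $\eta=(1600L)^{-2}$ and $B=3/\eps_0^2$. Suppose that $k\le\eps_0^3e^{\eta d}/3$, that is, $Bk/\eps_0\le e^{\eta d}$.

Let $S$ be the set where the first marginal of $Q$ has density greater than $B$ with respect to $\gamma$. Then $\gamma(S)\le1/B$. The first marginal of $\Pi$ has density $|x|^2/d$, whose second moment is at most $3$. Hence
\[
Q(S\times\R^d)\le\eps_0+\sqrt{3/B}=2\eps_0 .
\]
Define $S'$ in the same way for the second marginal. Restrict $Q$ to $(\R^d\setminus S)\times(\R^d\setminus S')$. The result is a sum of $k$ product measures, and both of its marginals have density at most $B$. Now discard the summands of mass less than $\eps_0/k$. In total we have removed mass at most $5\eps_0$.

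After normalization, both factors of each remaining summand have density at most $Bk/\eps_0\le e^{\eta d}$. By Lemma~\ref{lem:projection}, the expectation of $\psi(Z)$ under such a summand is at most
\[
0.01+L\bigl(8\sqrt\eta+2e^{-d/8}\bigr)\le0.02
\]
for large $d$. Since $\psi\le1$, we get $\int\psi(Z)\,dQ\le0.02+5\eps_0\le0.07$. But \eqref{eq:test} gives $\int\psi(Z)\,dQ\ge0.18-2\eps_0L=0.16$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_theorem}(b)]
Let $d=\lfloor\sqrt r\rfloor$. Choose a finite partition of $\R^d$ into sets $C_1,\dots,C_n$ of positive measure, so fine that $Z^2$ is within $\eps_0$ in $L^1(\gamma\otimes\gamma)$ of its conditional expectation on the cells $C_i\times C_j$. Define
\[
P_{ij}=\Pi(C_i\times C_j)=\frac1d\tr(X_iX_j),\qquad\text{where}\quad X_i=\int_{C_i}xx^T\,d\gamma(x).
\]
The $X_i$ are symmetric $d\times d$ matrices. So $P$ is a probability matrix of rank at most $d(d+1)/2\le r$.

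Suppose that a matrix in the $k$-th mixture model is within $\eps_0$ of $P$. Spread each of its entries over the corresponding cell, proportionally to $\gamma\otimes\gamma$. This gives a mixture of $k$ product measures within $L^1$-distance $2\eps_0$ of $\Pi$. By Proposition~\ref{prop:gaussian} we have $k>\eps_0^3e^{\eta d}/3$, which is at least $e^{c\sqrt r}$ for large $r$ with $c=\eta/2$.
\end{proof}

The matrices $X_i$ in this proof are positive semidefinite. So the matrices of positive semidefinite rank at most $\sqrt r$ are already as hard to approximate as any matrices of rank $r$, up to the constant in the exponent.

\section{Open Problems}\label{section:problems}

Theorem~\ref{main_theorem} settles the dependence on the rank, but not the dependence on the error. For $\eps$ much smaller than $r^{-1/4}$, the covering bound $(3/\eps)^r$ is better than part (a), and we have no lower bound that improves as $\eps$ decreases.

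\begin{question}
Is $\kappa(r,\eps)\le C_r\,\eps^{-O(\sqrt r)}$ for fixed $r$ and $\eps\to0$? Can the factor $\eps^{-2}$ in Theorem~\ref{main_theorem}(a) be replaced by $\log(2/\eps)$?
\end{question}

The splitting in Proposition~\ref{prop:splitting} comes from a minimization over an infinite set, and the proof does not say how to find it.

\begin{question}
Can an approximation as in Theorem~\ref{theorem:upper} be computed in time $\exp(\sqrt r\operatorname{poly}(1/\eps))\operatorname{poly}(m,n)$?
\end{question}

Mixture models are also defined for more than two observed variables. Our argument does not iterate, because reweighting a group of variables can destroy the low rank within that group.

\begin{question}
Fix $p\ge3$ and a small $\eps>0$. How many product distributions are needed to approximate every probability tensor of order $p$ whose flattenings have rank at most $r$?
\end{question}

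\end{document}
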